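# Unramified towers that are not virtually solvable, and large simple groups ramified at one prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit number fields whose maximal unramified extension has infinitely many non-isomorphic nonabelian simple composition factors. Such an extension lies in the class field tower of no number field. We also show that, for every odd prime $p$, infinitely many of the groups $\mathrm{PSL}_2(\mathbb F_{p^k})$ occur as Galois groups of everywhere unramified extensions of number fields ramified only at $p$. The proofs use the trace formula modulo $p$ over totally real fields of growing degree. No machine computation is needed.

## 1. Introduction

Write $K^{\rm ur}$ for the maximal everywhere unramified extension of a number field $K$. A *composition factor* of a profinite group is a composition factor of one of its finite continuous quotients. The phrase "ramified only at $p$" places no condition on the infinite places.

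### Previous results

**Unramified towers.** Golod and Shafarevich [GS] proved that $K^{\rm ur}/K$ can be infinite. Hoelscher [Ho], following examples of Schmithals and Schoof, studied such towers for fields ramified only at $2$, $3$ or $5$. Hajir, Maire and Ramakrishna [HMR1] noted a gap in her argument. They proved that for every $p$, some solvable field ramified only at $p$ has an infinite $p$-class field tower. Maire [Ma] found fields of class number one with an infinite unramified extension.

In all these constructions, the extension produced becomes prosolvable after a finite step. To my knowledge, no number field $K$ was known for which $\mathrm{Gal}(K^{\rm ur}/K)$ has no open prosolvable subgroup.

**One ramified prime.** Gross conjectured that for each $p$ there is a nonsolvable Galois number field ramified only at $p$. For $p\ge 11$ this follows from Serre's work on modular forms of level one. The other cases were settled using computed automorphic forms: $p=2$ by Dembélé [De], $p=3,5$ by Dembélé, Greenberg and Voight [DGV], and $p=7$ by Dieulefait [Di].

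These results give finitely many nonabelian simple groups for each $p$. Wiese [Wie] obtained $\mathrm{PSL}_2(\mathbb F_{p^k})$ with $k$ unbounded, but with an auxiliary ramified prime that varies with $k$. To my knowledge, infinitely many nonabelian simple composition factors were not known for any single ramified prime.

### New results

Throughout, $p$ is an odd prime.

**Theorem A.** *Let $S$ be a set of $14$ primes, each congruent to $1$ modulo $p$ and to $3$ modulo $4$, and let $m$ be their product. Let $E$ be the elliptic curve $y^2=x^3-x^2+x$, and put*
$$K=\mathbb Q\big(\mu_{pm},\ \sqrt[p]{p},\ \sqrt[p]{1+p},\ E[3]\big).$$
*Then $\mathrm{PSL}_2(\mathbb F_{p^k})$ is a composition factor of $\mathrm{Gal}(K^{\rm ur}/K)$ for infinitely many $k$.*

For $p=3$ one may take $S=\{7,19,31,43,67,79,103,127,139,151,163,199,211,223\}$. The theorem has three immediate consequences.

1. No open subgroup of $\mathrm{Gal}(K^{\rm ur}/K)$ is prosolvable. Hence $K^{\rm ur}$ lies in the Hilbert class field tower of no number field.
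2. The supernatural degree $[K^{\rm ur}:K]$ is divisible by infinitely many primes, by Zsigmondy's theorem applied to $p^k-1$.
3. Galois number fields of bounded root discriminant can have arbitrarily large nonabelian simple composition factors.

Let $\mathbb Q_n$ be the subfield of degree $p^n$ of $\mathbb Q(\mu_{p^{n+1}})$.

**Theorem B.** *There is $c=c(p)>0$ such that, for all large $n$, the field $\mathbb Q_n$ has a Galois extension ramified only at $p$ with group $\mathrm{PSL}_2(\mathbb F_{p^k})$ or $\mathrm{PGL}_2(\mathbb F_{p^k})$, where $p^k\ge c\,p^n/n$.*

This gives a uniform proof of Gross's conjecture for odd $p$, with infinitely many simple groups in place of one.

**Theorem C.** *For infinitely many $k$, there is a number field ramified only at $p$ which has an everywhere unramified Galois extension with group $\mathrm{PSL}_2(\mathbb F_{p^k})$.*

The method does not treat $p=2$ and does not determine which $k$ occur. In Theorem C the base field varies with $k$. In Theorem A it is fixed, but several primes ramify in it.

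### Method

We use mod $p$ Galois representations of Hilbert modular forms, as Gross suggested for [De, DGV]. The base field $F$ runs through either the fields $\mathbb Q_n$ or a Golod–Shafarevich tower. Our forms are twists of Steinberg above $p$. When $p$ splits completely in $F$, this confines the ramification above $p$ to one fixed local field.

The main difficulty is to make the residual images large. A lower bound for heights shows that only torsion classes contribute to the trace of a Hecke operator of small degree. We choose the operator so that exactly one class survives. Up to harmless factors, its contribution is a relative class number, and this is prime to $p$ throughout the tower. The operator can be taken divisible by any prescribed monic polynomial of small degree in one Hecke operator. So the mod $p$ eigenvalues cannot all lie in small finite fields.

This reverses the use of trace formulas to prove indivisibility of class numbers, due to Hartung and Wiles (see [Wi2]). It is a mod $p$ counterpart of Serre's argument for the growth of Hecke fields [Se]. Heights were used for limit multiplicity over varying fields by Frączyk [Fr].

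## 2. Two families of totally real fields

Put $d=1$ if $p\equiv3\pmod 4$ and $d=p$ if $p\equiv1\pmod4$. Put $d'=p/d$ and $k_0=\mathbb Q(\sqrt{-d})$. The prime $2$ ramifies in $k_0$, and $p$ does not split. The class number of $k_0$ is less than $p$, by Dirichlet's class number formula.

We use an auxiliary prime $q$ satisfying
$$q\equiv 2\pmod 3,\qquad q\equiv -p\pmod 4,\qquad \Big(\frac qp\Big)=-1.\tag{1}$$
Then $q\nmid 6p$ and $q\not\equiv1\pmod p$. By quadratic reciprocity, $q$ splits in $k_0$ and is inert in both $\mathbb Q(\sqrt{-d'})$ and $\mathbb Q(\sqrt{-3})$.

**The cyclotomic case.** Here $F=\mathbb Q_n$ with $n\geq 1$, and $\mathfrak p$ is its unique prime above $p$. By Linnik's theorem, we may choose $q$ satisfying (1) with
$$q^{p-1}\equiv1\pmod{p^{n+1}},\qquad \log q=O(n).$$
Then $q$ splits completely in $F$. Implied constants in this case depend only on $p$.

**The tame case.** Fix $S$ as in Theorem A and any $q$ satisfying (1). Then $2,p,q\notin S$, and every prime of $S$ is inert in $k_0$. Let $F_\infty$ be the maximal pro-$p$ extension of $\mathbb Q$ such that

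- it is unramified outside $S$;
- its ramification indices divide $p$;
- the primes $2,p,q$ split completely in it.

Here $F\neq\mathbb Q$ is any finite Galois subextension of $F_\infty/\mathbb Q$. Constants in this case are independent of $F$.

**Lemma 1.** *The extension $F_\infty/\mathbb Q$ is infinite.*

*Proof.* This is the usual cutting argument; compare [HMR2]. The Galois group of the maximal pro-$p$ extension of $\mathbb Q$ unramified outside $S$ has a minimal presentation with $14$ generators and $14$ relations [Ko, §11.4]. To obtain $\mathrm{Gal}(F_\infty/\mathbb Q)$, we kill the $p$-th powers of $14$ inertia generators and three Frobenius elements.

The generator rank $g$ and relation rank $r$ of the quotient therefore satisfy $g\ge11$ and $r-g\le17$. If it were finite, the Golod–Shafarevich inequality would give $r-g>g^2/4-g>19$. ∎

In both cases $F/\mathbb Q$ is a Galois $p$-extension, so $F$ is totally real of odd degree. It is unramified at $2$, and $q$ splits completely. No prime ramified in $F$ splits in $k_0$. Put $L=F(\sqrt{-d})$.

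**Lemma 2.** *The cokernel of $\mathrm{Cl}(F)\to\mathrm{Cl}(L)$ and the group of roots of unity of $L$ both have order prime to $p$.*

*Proof.* The only quadratic subfield of $L$ is $k_0$, which is ramified at $2$. Hence $\mu_p\not\subset L$.

The $p$-part of the cokernel is the minus part of the $p$-class group of $L$. Suppose it is nonzero. Then it has a quotient $Z$ of order $p$ on which the $p$-group $\mathrm{Gal}(L/k_0)$ acts trivially. Let $M/L$ be the corresponding unramified extension. It is Galois over $\mathbb Q$.

Put $\Pi=\mathrm{Gal}(M/k_0)$, and let $c\in\mathrm{Gal}(M/\mathbb Q)$ be an involution. Then $Z$ is central in $\Pi$, and $c$ acts by $-1$ on $Z$ and trivially on $\Pi/Z$. Since $|\Pi|$ is odd, the centralizer $C$ of $c$ in $\Pi$ maps onto $\Pi/Z$. Thus $\Pi=C\times Z$. All involutions of $\mathrm{Gal}(M/\mathbb Q)$ are conjugate and $C$ is normal, so they all have centralizer $C$ in $\Pi$.

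Let $I\subset\Pi$ be a nontrivial inertia group of $M/k_0$. The underlying rational prime ramifies in $F$, so it does not split in $k_0$. The decomposition group over $\mathbb Q$ therefore contains an involution $c'$. This involution normalizes $I$, so $[c',I]\subset I\cap Z=1$ and $I\subset C$.

Hence $M^C/k_0$ is an unramified cyclic extension of degree $p$. This contradicts $p\nmid h(k_0)$. ∎

Let $h(\alpha)$ denote the absolute logarithmic Weil height of an algebraic number $\alpha$.

**Lemma 3.** *There is $\varepsilon>0$, independent of $F$, such that the following hold.*

(a) *If $\alpha$ lies in a quadratic extension of $F$, is a unit above $2$, and has $h(\alpha)<\varepsilon$, then $\alpha$ is a root of unity.*

(b) *If $\alpha$ is a root of unity of order $r>2$ with $\alpha+\alpha^{-1}\in F$, then $r$ is $4$, $3^j$ or $2\cdot3^j$.*

*Proof.* (a) Amoroso and Zannier [AZ] proved that nonzero algebraic numbers of bounded degree over $\mathbb Q^{\rm ab}$, other than roots of unity, have height bounded below by a positive constant. This settles the cyclotomic case.

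In the tame case we argue as in [BZ]. The local degrees of $F(\alpha)$ at $2$ are at most $2$. So $\alpha^3\equiv1$ modulo each prime above $2$, whence $\alpha^6\equiv1\pmod 2$ and $\alpha^{12}\equiv1\pmod4$. If $\alpha^{12}\ne1$, then
$$\log4\le h(\alpha^{12}-1)\le12h(\alpha)+\log2.$$
Thus $\varepsilon=(\log2)/12$ works.

(b) Since $\varphi(r)/2$ is odd, $r$ is $4$, $\ell^j$ or $2\ell^j$ for an odd prime $\ell$. Suppose $\ell>3$. Then $\mathbb Q\ne\mathbb Q(\mu_\ell)^+\subset F$. In the cyclotomic case this forces $\ell=p$ and $p\mid(p-1)/2$. In the tame case it forces $2\equiv\pm1\pmod\ell$. Both are impossible. ∎

**Lemma 4.** *In the cyclotomic case, for large $n$ there is a set $\mathcal D$ of $O(1)$ primes of $F$ with the following properties. Each $v\in\mathcal D$ is prime to $2p$, splits in $L$, and has $\log Nv=O(n)$. In every quadratic extension of $F$ ramified only at $p$, some $v\in\mathcal D$ is inert.*

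*Proof.* Let $X_n$ be the group of characters of $G_{\mathbb Q_n}$ of order at most $2$ that are unramified outside $p\infty$. Those unramified at $\mathfrak p$ form a subgroup of index at most $2$. This subgroup injects into the dual of $\mathrm{Cl}(\mathbb Q(\mu_{p^{n+1}}))$, because $\mathfrak p$ is totally ramified in that field.

By Washington's theorem [Wa], the $2$-parts of these class numbers are bounded. So $|X_n|$ is bounded. The restriction maps $X_n\to X_{n+1}$ are injective, and hence bijective for all $n\geq j$, for some fixed $j$.

Let $n>j$, and let $M/\mathbb Q_j$ correspond to a nontrivial element of $X_j$. Then $M\not\subset\mathbb Q_n(\sqrt{-d})$, since $\mathbb Q_j(\sqrt{-d})$ is ramified above $2$. The extension $M\mathbb Q_n(\sqrt{-d})/\mathbb Q_j$ is abelian, with finite conductor dividing $4p^{n+1}$.

In an abelian extension of a fixed number field, every element is the Frobenius of an unramified prime whose norm is polynomially bounded in the norm of the conductor. This is Weiss's theorem; see [TZ, Theorem 1.1]. So there is a prime of $\mathbb Q_j$ of norm $e^{O(n)}$ that is inert in $M$ and splits completely in $\mathbb Q_n(\sqrt{-d})$. For each $M$, put one prime of $F$ above it into $\mathcal D$. ∎

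## 3. The trace formula modulo $p$

### 3.1 A local representation at 2

The curve $E$ has conductor $24$. Its local component $\pi_{E,2}$ has trivial central character and conductor exponent $3$, so it is supercuspidal.

Let $D_2$ be the quaternion division algebra over the $2$-adic numbers, with maximal ideal $\mathfrak P$. Let $\tau$ be the representation of $D_2^\times$ corresponding to $\pi_{E,2}$ under the Jacquet–Langlands correspondence.

**Lemma 5.** *The character of $\tau$ is integer valued and takes the value $\pm1$ at every $\gamma$ with $\gamma^2=-d$. The projective image of the Langlands parameter of $\pi_{E,2}$ is $A_4$ or $S_4$.*

*Proof.* The representation $\tau$ is trivial on the centre. Conductor exponent $3$ means that it is trivial on $1+\mathfrak P^2$ but not on $1+\mathfrak P$.

The quotient of $D_2^\times$ by the centre and $1+\mathfrak P^2$ is $S_4$, generated by the Hurwitz units and $1+i$. The image of $1+\mathfrak P$ is the normal four-group. So $\tau$ is one of the two faithful three-dimensional irreducible representations of $S_4$.

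Since $\mathrm{Nrd}(\gamma-1)=1+d\equiv2\pmod4$, the unit $\gamma$ has nontrivial image in $S_4$. This image is an involution, so it has trace $\pm1$.

If the parameter were induced, we would have $\tau\cong\tau\otimes(\theta\circ\mathrm{Nrd})$ for a nontrivial quadratic character $\theta$. Then $\theta\circ\mathrm{Nrd}$ would be the sign character of $S_4$, whereas $\tau\not\cong\tau\otimes\mathrm{sgn}$. So the projective image is a finite solvable subgroup of $\mathrm{PGL}_2(\mathbb C)$ that is neither cyclic nor dihedral. ∎

### 3.2 The quaternion algebra

For $v\mid p$, let $\psi_v$ be the unramified quadratic character of $F_v^\times$. Define a set $\Sigma$ of primes of $F$ as follows.

- In the cyclotomic case, $\Sigma=\{\mathfrak p\}$.
- In the tame case, $\Sigma$ consists of all primes above $p$ together with two primes $w_1,w_2$ above $2$.

Both $|\Sigma|$ and $[F:\mathbb Q]$ are odd. So there is a totally definite quaternion algebra $D/F$ whose finite ramification set is $\Sigma$. No prime of $\Sigma$ splits in $L$, so $D$ contains an element $\gamma_0$ with $\gamma_0^2=-d$.

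Let $G$ be the algebraic group $D^\times/F^\times$. Define representations of $G(F_v)$ for $v\in\Sigma$ by
$$\tau_v=\psi_v\circ\mathrm{Nrd}\quad(v\mid p),\qquad \tau_{w_1}=\tau_{w_2}=\tau.$$
Put $U_v=G(F_v)$ for $v\in\Sigma$. Using a maximal order of $D$, put $U_v=\mathrm{PGL}_2(\mathcal O_v)$ for $v\notin\Sigma$. Give each $U_v$ volume $1$.

For noncentral $\gamma\in D^\times$, let $Y_\gamma$ be the torus $F(\gamma)^\times/F^\times$. Let $Y_v^0\subset Y_\gamma(F_v)$ be the image of the units of the maximal order of $F(\gamma)\otimes F_v$, and give it volume $1$. Put
$$O_v(\gamma,f)=\int_{Y_\gamma(F_v)\backslash G(F_v)}f(x^{-1}\gamma x)\,dx.$$

For $v\notin\Sigma$, let $\delta_j$ be the characteristic function of the elements that move the base vertex of the Bruhat–Tits tree by distance $j$. The usual Hecke operator is $T_v=\delta_1$, and $T_v^2=\delta_2+(Nv+1)\delta_0$.

**Lemma 6.** *Let $v\notin\Sigma$ and $N=Nv$. Suppose the eigenvalues of $\gamma$ are units at $v$ with distinct reductions. Then*
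$$O_v\Big(\gamma,\sum_j c_j\delta_j\Big)=c_0+(N\mp1)\sum_{j\ge1}N^{j-1}c_{2j},$$
*with the minus sign if $v$ splits in $F(\gamma)$ and the plus sign if it is inert. In the split case, $O_v(\gamma,P(T_v))$ is the constant term of $P(z+N/z)$, for every polynomial $P$.*

*Proof.* In the inert case $\gamma$ fixes exactly one vertex, and the integral is a sum over all vertices. In the split case its fixed set is an apartment, and the integral is a sum over vertices modulo a unit translation along it.

In either sum there are $(N\mp1)N^{j-1}$ vertices at distance $j\geq1$ from the fixed set. Each is moved by distance $2j$. This proves the formula.

The Satake isomorphism $T_v\mapsto z+N/z$ sends $\delta_j$, for $j\ge1$, to
$$z^j+(N/z)^j+(1-N^{-1})\sum_{0<i<j}z^{j-i}(N/z)^i.$$
Comparing constant terms proves the last assertion. ∎

### 3.3 Avoiding the roots of given polynomials

Fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$, so that algebraic integers can be reduced to $\overline{\mathbb F}_p$. Write $a_v(\pi)$ for the eigenvalue of $T_v$ on $\pi$.

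**Proposition 7.** *Let $\mathcal P$ be a finite set of primes of $F$ that are prime to $2p$ and split in $L$. Assume that two primes $\mathfrak q_1,\mathfrak q_2$ above $q$ lie outside $\mathcal P$. For $v\in\mathcal P$, let $R_v\in\mathbb Z[X]$ be monic of degree $e_v\ge1$. Assume*
$$2\log q+\sum_{v\in\mathcal P}e_v\log Nv<\varepsilon\,[F:\mathbb Q].\tag{2}$$
*Then there are a finite set $W$ of primes, disjoint from $\Sigma\cup\mathcal P$, and a cuspidal automorphic representation $\pi$ of $\mathrm{GL}_2(\mathbb A_F)$ of parallel weight $2$ and trivial central character, such that:*

1. *for $v\in\Sigma$, $\pi_v$ corresponds to $\tau_v$ under Jacquet–Langlands;*
2. *for $v\notin\Sigma\cup W$, $\pi_v$ is unramified;*
3. *for $v\in W$, $p$ is a square in $F_v$, and $\pi_v$ is the twist of an unramified representation by a character of order at most $2$;*
4. *for $v\in\mathcal P$, the reduction of $R_v(a_v(\pi))$ is nonzero.*

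*Proof.* **Step 1: the test function.** Put $\mathcal P'=\mathcal P\cup\{\mathfrak q_1,\mathfrak q_2\}$. For $v\in\mathcal P$, define $C_v\in\mathbb Z[X]$ by
$$C_v(z+Nv/z)=z^{e_v}+(Nv/z)^{e_v}.$$
Set
$$P_v=R_vC_v\quad(v\in\mathcal P),\qquad P_{\mathfrak q_1}=X^2-(q+1),\qquad P_{\mathfrak q_2}=2(q+1)-X^2.$$

Let $V\subset F^\times/F^{\times2}$ be the finite group of classes with even valuation outside $\Sigma\cup\mathcal P'$. For each $u\in V\setminus\{1,p\}$, use Chebotarev's theorem to choose an odd prime outside $\Sigma\cup\mathcal P'$ at which $p$ is a square and $u$ is not. Let $W$ be the set of these primes. For $v\in W$, let $U_v^+\subset U_v$ be the index two subgroup of elements with square determinant.

Define $f=\prod_v f_v$ on $G(\mathbb A_{F,f})$ by
$$f_v=\begin{cases}\operatorname{tr}\tau_v,&v\in\Sigma,\\ P_v(T_v),&v\in\mathcal P',\\ 2\cdot\mathbf 1_{U_v^+},&v\in W,\\ \mathbf 1_{U_v},&\text{otherwise.}\end{cases}$$
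In particular $f_{\mathfrak q_1}=\delta_2$ and $f_{\mathfrak q_2}=(q+1)\delta_0-\delta_2$. Hence $f(1)=0$.

Let $f$ act on the locally constant functions on the compact space $G(F)\backslash G(\mathbb A_{F,f})$. The trace formula for a compact quotient reads
$$\operatorname{Tr}f=\sum_{[\gamma]\neq1}\frac1{\iota(\gamma)}\operatorname{vol}\big(Y_\gamma(F)\backslash Y_\gamma(\mathbb A_{F,f})\big)\prod_vO_v(\gamma,f_v).\tag{3}$$
The sum is over conjugacy classes of $G(F)$. The number $\iota(\gamma)\in\{1,2\}$ is the index of $Y_\gamma(F)$ in the centralizer of $\gamma$.

**Step 2: only $\gamma_0$ contributes.** Let $\gamma\in D^\times$ give a nonzero term in (3). Then $\mathrm{Nrd}\,\gamma$ lies in $V$ and is a square at every prime of $W$. Therefore
$$\mathrm{Nrd}\,\gamma\in F^{\times2}\cup pF^{\times2}.\tag{4}$$

Put $\alpha=\gamma/\bar\gamma$, an element of the CM field $F(\gamma)$. It has absolute value $1$ at every infinite place, and is a unit above every prime that does not split in $F(\gamma)$.

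At the two primes above a split prime $v$, the valuations of $\alpha$ are $\pm t$, where $t$ is the translation length of $\gamma$ on the tree. The support of $f_v$ forces $t\le\deg P_v$ for $v\in\mathcal P'$, and $t=0$ otherwise. So $\alpha$ is a unit above $2$, and (2) gives
$$h(\alpha)\le\frac1{2[F:\mathbb Q]}\sum_{v\in\mathcal P'}\deg P_v\cdot\log Nv<\varepsilon.$$
By Lemma 3, $\alpha$ is a root of unity, and its order $r>1$ falls into one of three cases.

- **$r=4$.** Then $\gamma\in F^\times(1+\alpha)$, so $\mathrm{Nrd}\,\gamma\in2F^{\times2}$. This contradicts (4), because $F$ has odd degree.
- **$r=3^j$ or $2\cdot3^j$, with $j\geq1$.** We may scale so that $\gamma=1+\alpha$. Then $F(\gamma)=F(\sqrt{-3})$.
- **$r=2$.** Then $\gamma$ has trace zero. By (4), we may scale so that $\gamma^2=-d$ or $\gamma^2=-d'$.

In the second case, and when $\gamma^2=-d'$, the prime $\mathfrak q_2$ is inert in $F(\gamma)$. Lemma 6 applies because $q\nmid6p$, and gives
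$$O_{\mathfrak q_2}(\gamma,f_{\mathfrak q_2})=(q+1)-(q+1)=0.$$
So $\gamma^2=-d$, and $\gamma$ is conjugate to $\gamma_0$ by the Skolem–Noether theorem.

**Step 3: the remaining term is a $p$-adic unit.** Write $Y=Y_{\gamma_0}$ and $Y^0=\prod_vY_v^0$. The volume in (3) is
$$\frac{|\operatorname{coker}(\mathrm{Cl}(F)\to\mathrm{Cl}(L))|}{|Y(F)\cap Y^0|}.$$
The map $y\mapsto y/\bar y$ embeds $Y(F)\cap Y^0$ in the roots of unity of $L$. By Lemma 2, the volume lies in $\mathbb Z_{(p)}^\times$.

For $v\notin\Sigma$, the element $\gamma_0$ is a unit generating the maximal order of $L\otimes F_v$. When $v\mid2$, this holds because $1+\gamma_0$ is a root of the Eisenstein polynomial $X^2-2X+1+d$. The vertices fixed by $\gamma_0$ thus form a single $Y(F_v)$-orbit, with stabilizer $Y_v^0$. Hence $O_v(\gamma_0,\mathbf 1_{U_v})=1$.

The remaining local factors are as follows.

| Prime $v$ | $O_v(\gamma_0,f_v)$ | Reason |
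|---|---|---|
| $v\in W$ | $2$ | $d$ is a square in $F_v$ |
| $v\in\Sigma$ | $\pm1$ or $\pm\frac12$ | $\operatorname{tr}\tau_v(\gamma_0)=\pm1$ and $\operatorname{vol}Y(F_v)\in\{1,2\}$ |
| $\mathfrak q_1$ | $q-1$ | Lemma 6, split case |
| $\mathfrak q_2$ | $2$ | Lemma 6, split case |
| $v\in\mathcal P$ | $2(Nv)^{e_v}$ | constant term of $P_v(z+Nv/z)$ |

Each is a $p$-adic unit. Therefore $\operatorname{Tr}f\in\mathbb Z_{(p)}^\times$.

**Step 4: the spectral side.** Decomposing into automorphic representations $\pi'$ of $G$ that are trivial at infinity gives
$$\operatorname{Tr}f=\sum_{\pi'}n(\pi')\prod_{v\in\mathcal P'}P_v(a_v(\pi')).$$
Here the $n(\pi')$ are integers and the $a_v(\pi')$ are algebraic integers. The sum is over the finitely many $\pi'$ such that $\pi'_v\cong\tau_v$ for $v\in\Sigma$, $\pi'_v$ has a $U_v^+$-fixed vector for $v\in W$, and $\pi'_v$ is unramified elsewhere.

By Step 3, some summand has nonzero reduction. Fix the corresponding $\pi'$. It satisfies property 4, since $R_v$ divides $P_v$.

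For $v\in W$, the group $U_v$ acts on some line of $\pi'_v$ through $U_v/U_v^+$. So $\pi'_v$, or its twist by a ramified quadratic character, is unramified.

It remains to check that $\pi'$ is not one-dimensional. In the tame case this is clear, since $\dim\tau=3$. In the cyclotomic case we use the following fact, valid for characters of finite order with values in any field of characteristic different from $2$.

> $(*)$ There is no idele class character $\chi$ of $F$ such that $\chi_{\mathfrak p}=\psi_{\mathfrak p}$, $\chi^2$ is unramified at $W$, and $\chi$ is unramified at all other finite primes.

To see this, evaluate $\chi$ on the principal idele $p$. The number $p$ is positive, is a unit away from $\mathfrak p$, and is the square of a unit at each prime of $W$. So $\chi_v(p)=1$ for all $v\ne\mathfrak p$. But $\psi_{\mathfrak p}(p)=(-1)^{p^n}=-1$, a contradiction.

A one-dimensional $\pi'$ would be $\chi\circ\mathrm{Nrd}$ with $\chi^2=1$, which $(*)$ excludes. The global Jacquet–Langlands correspondence [JL] now transfers $\pi'$ to the required $\pi$. ∎

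## 4. Large residual images

Let $\pi$ be as in Proposition 7. It has an associated representation $\rho:G_F\to\mathrm{GL}_2(\overline{\mathbb Q}_p)$ with cyclotomic determinant. We use two standard properties.

**(G1)** At primes $v\nmid p$, the representation $\rho$ is compatible with the local Langlands correspondence (Carayol [Ca]; note that $[F:\mathbb Q]$ is odd). In particular, for $v\notin\Sigma\cup W$ it is unramified, and Frobenius has characteristic polynomial $X^2-a_v(\pi)X+Nv$. For $v\in W$, inertia acts through the scalars $\pm1$.

**(G2)** For $v\mid p$,
$$\rho|_{G_{F_v}}\cong\psi_v\otimes\begin{pmatrix}\chi_{\rm cyc}&*\\0&1\end{pmatrix}.$$
Indeed $\pi_v=\mathrm{St}\otimes\psi_v$, so the weight $2$ newform has Hecke eigenvalue $-1$ at every $v\mid p$. It is therefore ordinary, and [Wi1, Theorem 2] applies.

Let $\bar\rho$ be the reduction of a stable lattice. Let $H\subset\mathrm{PGL}_2(\overline{\mathbb F}_p)$ be its projective image, and let $F_\pi/F$ be the corresponding extension with group $H$.

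**Lemma 8.**

(a) *$F_\pi/F$ is unramified at all finite primes outside $\Sigma$.*

(b) *For $v\mid p$, the completions of $F_\pi$ above $v$ lie in $F_v\big(\mu_p,(F_v^\times)^{1/p}\big)$.*

(c) *In the tame case, the decomposition groups at $w_1,w_2$ are $A_4$ or $S_4$, and the completions of $F_\pi$ above $w_i$ lie in $F_{w_i}(E[3])$.*

*Proof.* Part (a) follows from (G1).

By (G2), the projective representation at $v\mid p$ is given by the mod $p$ cyclotomic character and a class in
$$H^1(F_v,\overline{\mathbb F}_p(1))=F_v^\times\otimes\overline{\mathbb F}_p.$$
Both become trivial over the field in (b).

For (c), note that $F_{w_i}$ is the field of $2$-adic numbers. By (G1), the projectivization of $\rho|_{G_{F_{w_i}}}$ has the same kernel as that of the $3$-adic Tate module of $E$. By Lemma 5, the common image is $A_4$ or $S_4$.

On a finite subgroup of $\mathrm{PGL}_2(\overline{\mathbb Z}_\ell)$, the kernel of reduction is a normal $\ell$-subgroup. Neither $A_4$ nor $S_4$ has a nontrivial normal subgroup of odd order. So reduction modulo $p$, respectively modulo $3$, does not change these two kernels. This proves (c). ∎

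**Proposition 9.** *If $[F:\mathbb Q]$ is large, one can choose $\pi$ so that $H$ is $\mathrm{PSL}_2(\mathbb F_{p^k})$ or $\mathrm{PGL}_2(\mathbb F_{p^k})$, with*
$$p^k\gg p^n/n\quad\text{in the cyclotomic case},\qquad p^k\gg[F:\mathbb Q]\quad\text{in the tame case}.$$

*Proof.* Take $\mathcal D$ from Lemma 4 in the cyclotomic case, and $\mathcal D=\emptyset$ in the tame case. Choose distinct primes $\mathfrak q_1,\mathfrak q_2,\mathfrak q_3$ above $q$ and outside $\mathcal D$. Put $\mathcal P=\mathcal D\cup\{\mathfrak q_3\}$, and
$$R_v=X\quad(v\in\mathcal D),\qquad R_{\mathfrak q_3}=\prod_{j=1}^B\big(X^{2p^j}-X^2\big).$$

We have $\deg R_{\mathfrak q_3}\le3p^B$. So the left side of (2) is $O(np^B)$ in the cyclotomic case and $O(p^B)$ in the tame case. We can therefore satisfy (2) with $B\ge2$ and with $p^B\gg p^n/n$, respectively $p^B\gg[F:\mathbb Q]$. Let $\pi$ be given by Proposition 7.

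By Dickson's classification, a finite subgroup of $\mathrm{PGL}_2(\overline{\mathbb F}_p)$ is of one of the following kinds:

- contained in a Borel subgroup;
- dihedral;
- isomorphic to $A_4$, $S_4$ or $A_5$;
- conjugate to $\mathrm{PSL}_2(\mathbb F_{p^k})$ or $\mathrm{PGL}_2(\mathbb F_{p^k})$ for some $k$.

In the tame case, $H$ contains $A_4$ by Lemma 8(c). Since $p$ is odd, this rules out the first two kinds.

In the cyclotomic case, suppose $\bar\rho$ is reducible. By (G2), one of its two constituent characters restricts to $\psi_{\mathfrak p}$ at $\mathfrak p$. By (G1), this character contradicts $(*)$. So $\bar\rho$ is irreducible.

If $H$ were dihedral, $\bar\rho$ would then be induced from a quadratic extension $M/F$ inside $F_\pi$. By Lemma 8(a) and Lemma 4, some $v\in\mathcal D$ is inert in $M$. Then $a_v(\pi)$ reduces to zero, contradicting the choice $R_v=X$. So the first two kinds are excluded in this case too.

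In both cases, consider
$$u=\frac{\operatorname{tr}\bar\rho(\mathrm{Frob}_{\mathfrak q_3})^2}{\det\bar\rho(\mathrm{Frob}_{\mathfrak q_3})}=\frac{\overline{a_{\mathfrak q_3}(\pi)}^{\,2}}{q}\in\overline{\mathbb F}_p,$$
where the bar denotes reduction. This depends only on the projective conjugacy class of Frobenius. By the choice of $R_{\mathfrak q_3}$, we have $u\notin\mathbb F_{p^j}$ for all $j\le B$.

An element of $A_4$, $S_4$ or $A_5$ has $u=2+\zeta+\zeta^{-1}$ with $\zeta$ of order at most $5$, so $u\in\mathbb F_{p^2}$. Hence $H$ is of the last kind. Then $u\in\mathbb F_{p^k}$, which forces $k>B$. ∎

## 5. Proofs of the theorems

### Proof of Theorem A

Work in the tame case. By Lemma 1 and Proposition 9, we can choose $F$ and $\pi$ with $k$ arbitrarily large. We claim that both steps of
$$K\subset FK\subset F_\pi K$$
are everywhere unramified. Since $K$ is totally complex, only finite primes matter.

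Only primes $s\in S$ ramify in $F$. They are tamely ramified, with index dividing $p$. Since $\mu_s\subset K$ and $p\mid s-1$, Abhyankar's lemma shows that $FK/K$ is unramified.

By Lemma 8(a), the second step can ramify only above $\Sigma$. For $v\mid p$, the field $F_v$ is the field of $p$-adic numbers, and its multiplicative group modulo $p$-th powers is generated by $p$ and $1+p$. So the primes of $FK$ above $p$ split completely in $F_\pi K$, by Lemma 8(b). The primes above $w_1$ and $w_2$ split completely by Lemma 8(c). This proves the claim.

The extension $K/\mathbb Q$ is Galois and solvable, because $\mathrm{GL}_2(\mathbb F_3)$ is solvable. Hence $\mathrm{Gal}(F_\pi K/FK)$ is a normal subgroup of $H$ with solvable quotient. It therefore contains the simple group $\mathrm{PSL}_2(\mathbb F_{p^k})$, with index at most $2$. Since $FK/K$ is Galois, this simple group is a composition factor of $\mathrm{Gal}(K^{\rm ur}/K)$. ∎

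### Proof of Theorem B

Apply Proposition 9 in the cyclotomic case. By Lemma 8(a), the extension $F_\pi/\mathbb Q_n$ is ramified only at $p$. ∎

### Proof of Theorem C

Apply Proposition 9 in the cyclotomic case at two levels $n_1<n$, so as to obtain arbitrarily large exponents $k_1<k_2$. Put $F=\mathbb Q_n$, and replace the first extension by its compositum with $F$.

We obtain Galois extensions $M_1,M_2$ of $F$, ramified only at $p$, such that $\mathrm{Gal}(M_i/F)$ contains $\mathcal S_i=\mathrm{PSL}_2(\mathbb F_{p^{k_i}})$ with index at most $2$. By Lemma 8(b), their completions above $p$ lie in
$$\Omega=F_{\mathfrak p}\big(\mu_p,(F_{\mathfrak p}^\times)^{1/p}\big).$$

The Galois group of the maximal pro-$p$ extension of $\mathbb Q$ ramified only at $p$ has abelianization $\mathbb Z_p$, by the Kronecker–Weber theorem. So it is procyclic, and the extension is $\bigcup_j\mathbb Q_j$. It follows that the class number of $F$ is prime to $p$, and that $F$ has exactly one cyclic extension of degree $p$ ramified only at $p$. Writing $\mathcal E=\mathcal O_F[1/p]^\times$, class field theory gives
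$$[F_{\mathfrak p}^\times:\mathcal E\,F_{\mathfrak p}^{\times p}]=p.$$

Let $R=F(\mu_p,\mathcal E^{1/p})$. This is a totally complex, finite, solvable Galois extension of $F$, ramified only at $p$. By the last formula, the degree of $\Omega$ over the completion of $R$ divides $p$. Hence one of the two steps in
$$R\subset RM_1\subset RM_1M_2$$
has local degree $1$ at a prime above $p$. All three fields are Galois over $F$, so that step has local degree $1$ at every prime above $p$. It is therefore everywhere unramified.

Suppose it is the $i$-th step. Its base field is Galois over $F$, and $\mathcal S_i$ is not a composition factor of that Galois group. So the Galois group of the step contains $\mathcal S_i$. The fixed field of $\mathcal S_i$ is ramified only at $p$ and has an everywhere unramified Galois extension with group $\mathcal S_i$. Since $k_1$ and $k_2$ were arbitrarily large, the theorem follows. ∎
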